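\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}

\begin{document}

\title{The spectrum of stable commutator length \\ in CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact nonpositively curved square complex in whose fundamental group the finite values of stable commutator length are exactly the non-negative right-computable numbers. This determines the spectrum of $\scl$ on CAT(0), cubulated and biautomatic groups. The main tool is an explicit square complex, associated to any finitely presented group, which reproduces its stable commutator lengths and its Gromov norm with no loss. We also characterize the seminorms that occur on the second homology of such complexes, and the simplicial volumes of closed $4$-manifolds with CAT(0) fundamental group.
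\end{abstract}

\section{Introduction}

Let $g$ be an element of the commutator subgroup $G'$ of a group $G$, and write $\cl(g)$ for the least number of commutators whose product is $g$. The limit $\scl(g) := \lim_{n} \cl(g^n)/n$ is the \emph{stable commutator length} of $g$. It extends by homogeneity to elements that have a power in $G'$, and is infinite on all others. Geometrically, it measures the complexity of the surfaces that bound multiples of a loop \cite{calegari}. We write $\scl(G)$ for the set of its finite values on $G$. The union of these sets over a class of groups is the \emph{spectrum} of that class. \\

Gromov asked whether $\scl$ is always rational in finitely presented groups \cite[6 C]{gromov}. Zhuang found transcendental values \cite{zhuang}, and Fournier-Facio and Lodha found algebraic irrational ones \cite{ffl}. Both constructions use lifts to the line of Thompson-like groups. The general problem is the following.

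\begin{question}[Calegari {\cite[Question 5.48]{calegari}}]
\label{q}
Which real numbers are stable commutator lengths in finitely presented groups?
\end{question}

There is one known restriction. A real number $\alpha$ is \emph{right-computable} if the set of rationals larger than $\alpha$ is recursively enumerable. Heuer proved that the spectrum of recursively presented groups consists exactly of the non-negative right-computable numbers \cite{heuer}. The same answer has been conjectured for Question \ref{q}; see \cite[Section 7]{ffl2}. \\

One might expect nonpositive curvature to impose much more. Stable commutator length is rational and computable in free groups \cite{free} and in certain graphs of groups \cite{gog}. In right-angled Artin groups, and hence in fundamental groups of special cube complexes, its positive values are bounded away from zero \cite{fft, heuergap}. Moreover CAT(0) groups have solvable word and conjugacy problems, so they cannot contain arbitrary recursively presented groups. We show that nonpositive curvature nevertheless imposes no restriction on the spectrum, even in dimension two.

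\begin{theorem}
\label{thm:main}
There is a compact nonpositively curved square complex whose fundamental group $G$ satisfies
$$\scl(G) = \{\alpha \geq 0 \mid \alpha \text{ is right-computable}\}.$$
\end{theorem}

The group $G$ is CAT(0), cocompactly cubulated, $C(4)$--$T(4)$ and biautomatic, and it has a finite two-dimensional classifying space. So the theorem determines the spectrum of each of these classes, and it contains the answer to Question \ref{q}. In particular every non-negative real algebraic number lies in $\scl(G)$, which answers the closing question of \cite{ffl}. There are also elements of $G$ whose $\scl$ is not a computable number.

The passage to nonpositive curvature is a general construction. Below, $\|\cdot\|$ is the Gromov norm (that is, the $\ell^1$-seminorm), and homology has integer coefficients.

\begin{theorem}
\label{thm:transfer}
Let $\Gamma$ be a finitely presented group. There are a compact nonpositively curved square complex with fundamental group $G$, an epimorphism $\pi : G \to \Gamma$, and a finitely generated submonoid $M \subset G$ with $\pi(M) = \Gamma$, such that:
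\begin{enumerate}
\item Every homogeneous quasimorphism on $G$ agrees on $M$ with the pullback of a homogeneous quasimorphism on $\Gamma$ of no larger defect. In particular $\scl_G(g) = \scl_\Gamma(\pi(g))$ for all $g \in M$.
\item For every homomorphism $\alpha : \Z^k \to H_2(\Gamma)$ there is a homomorphism $\tilde\alpha : \Z^k \to H_2(G)$ with $\pi_* \tilde\alpha = 2\alpha$ and $\|\tilde\alpha(v)\| = 2\|\alpha(v)\|$ for all $v$.
\end{enumerate}
\end{theorem}

On the second homology of a $3$-manifold, the Gromov norm is twice the Thurston norm, so it takes integer values on integral classes and is polyhedral \cite{thurston, gabai}. For square complexes we obtain the opposite picture. Call a seminorm $\nu$ on $\Z^k$ \emph{right-computable} if $\{(v,q) \in \Z^k \times \Q \mid \nu(v) < q\}$ is recursively enumerable. The Euclidean norm is an example.

\begin{theorem}
\label{thm:norm}
A seminorm on $\Z^k$ is the restriction of the Gromov norm to a subgroup $\Z^k \leq H_2(X)$, for some compact nonpositively curved square complex $X$, if and only if it is right-computable.
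\end{theorem}

Heuer and L\"oh asked whether every non-negative right-computable number is the simplicial volume of a closed $4$-manifold \cite[Question 1.1]{hl2}. Theorem \ref{thm:norm} shows that this can be achieved with CAT(0) fundamental groups.

\begin{corollary}
\label{cor:sv}
The simplicial volumes of closed connected oriented $4$-manifolds with CAT(0) fundamental group are exactly the non-negative right-computable numbers.
\end{corollary}

The idea behind Theorem \ref{thm:transfer} is that a quasimorphism cannot distinguish conjugate elements, so the relations of $\Gamma$ need only hold in $G$ up to conjugacy. We arrange that two positive words with the same value in $\Gamma$ become conjugate once they are padded to a large enough length $3^k$. A flat strip cannot choose where in a word to apply a relation, so we let the letters carry marks that indicate the place. The marks are moved by a variant of the linear bireversible automaton of Bondarenko, D'Angeli and Rodaro \cite{bdr}. The link between square complexes, automata and deterministic tilings goes back to Kari--Papasoglu \cite{kp} and Glasner--Mozes \cite{gm}.

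We apply this to a finitely presented group built from a subshift. Right-computable numbers appear in it as extremal frequencies, as in the work of Hochman and Meyerovitch \cite{hm}. The Milnor--Wood argument \cite{wood} converts frequencies into $\scl$, and a device similar to Higman's rope trick \cite{higman} provides a finite presentation. The passage from $\scl$ to homology classes and to manifolds follows Heuer and L\"oh \cite{hl1}.

\section{Preliminaries}

\subsection{Stable commutator length}

A function $\phi : G \to \R$ is a \emph{homogeneous quasimorphism} if $\phi(g^n) = n\phi(g)$ for all $g \in G$ and $n \in \Z$, and its \emph{defect} $D(\phi) := \sup_{g,h} |\phi(gh) - \phi(g) - \phi(h)|$ is finite. Such a function is invariant under conjugation, is additive on commuting elements, and is bounded by $D(\phi)$ on commutators \cite[Chapter 2]{calegari}. Let $Q(G)$ be the set of homogeneous quasimorphisms of defect at most $1$. It includes all homomorphisms to $\R$, so the following also holds when $\scl(g) = \infty$.

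\begin{theorem}[Bavard \cite{bavard}]
\label{thm:bavard}
For every $g \in G$ we have $\scl(g) = \frac12 \sup_{\phi \in Q(G)} \phi(g)$.
\end{theorem}

Let $S$ be a compact oriented surface with no disc or sphere component, mapped to a $K(G,1)$ so that its boundary components represent $g_1, \ldots, g_n$. Applying $\phi \in Q(G)$ to the surface relation of each component gives
\begin{equation}
\label{eq:surface}
|\phi(g_1) + \cdots + \phi(g_n)| \leq -\chi(S).
\end{equation}

\subsection{The Gromov norm}

The Gromov norm of $a \in H_2(G)$ is given by
\begin{equation}
\label{eq:norm}
\|a\| = \inf \frac{-2\chi(S)}{m}.
\end{equation}
The infimum is over $m \geq 1$ and closed oriented surfaces $S$ without sphere components that represent $ma$ in a $K(G,1)$ \cite[Section 2.3]{hl1}.

Given a presentation $G = F/N$ with $F$ free, let $\widehat{G} := F/[F,N]$. By Hopf's formula, $H_2(G)$ is the intersection of the central subgroup $N/[F,N]$ with $\widehat{G}'$. The commutator length of $a \in H_2(G)$ in $\widehat{G}$ is the least genus of a closed connected surface representing $a$ \cite[Section II.5]{brown}. It follows that
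\begin{equation}
\label{eq:hopf}
\|a\| = 4\scl_{\widehat{G}}(a).
\end{equation}
Indeed, the inequality $\leq$ is immediate from \eqref{eq:norm}. For the converse, replace each component of $S$ by a connected cover of the same large degree, and take the connected sum of these covers.

The next lemma is a standard cutting argument. More general forms are in \cite[Section 4]{ch}.

\begin{lemma}
\label{lem:amalgam}
Let $G = G_1 *_C G_2$.
\begin{enumerate}
\item If $\phi \in Q(G_1)$ vanishes on $C$, then $\phi(g) \leq 2\scl_G(g)$ for all $g \in G_1'$.
\item Suppose that $C$ is abelian, and let $\partial : H_2(G) \to C$ be the Mayer--Vietoris map. Then $\|a\| \geq 4\scl_{G_1}(\partial a) + 4\scl_{G_2}(\partial a)$ for all $a \in H_2(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $K(G,1)$ as a double mapping cylinder. Consider a map to it from a surface $S$ without disc or sphere components, sending $\partial S$ to $K(G_1,1)$. Make the map transverse to the middle copy of $K(C,1)$. Since $C$ injects and the target is aspherical, curves in the preimage that bound discs in $S$ can be removed by a homotopy, starting with the innermost. The remaining curves cut $S$ into surfaces $S_1, S_2$ without disc components, mapping to $K(G_1,1)$ and $K(G_2,1)$. We have $\chi(S) = \chi(S_1) + \chi(S_2)$ and $\chi(S_i) \leq 0$.

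For (1), suppose that $g^m$ is a product of $n \geq 1$ commutators in $G$. Take $S$ of genus $n$ with boundary $g^m$. Then \eqref{eq:surface} gives $m\phi(g) \leq -\chi(S_1) \leq 2n - 1$.

For (2), take $S$ closed and representing $ma$. The boundary components of $S_i$ represent elements of $C$ with sum $\pm m\,\partial a$. Quasimorphisms in $Q(G_i)$ are additive on $C$, so \eqref{eq:surface} and Theorem \ref{thm:bavard} give $-\chi(S_i) \geq 2m\scl_{G_i}(\partial a)$. We conclude by \eqref{eq:norm}.
\end{proof}

\subsection{Square complexes}

A finite presentation whose relators have length four defines a square complex with one vertex. It is \emph{nonpositively curved} if the link of the vertex has no cycle of length less than four. In that case its universal cover is CAT(0), and in particular contractible \cite[Chapter II.5]{bh}. The presentation then satisfies $C(4)$--$T(4)$, so the group is biautomatic \cite{gs}.

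\section{The square complex of a finitely presented group}
\label{sec:complex}

In this section we prove Theorem \ref{thm:transfer}. Fix a finite presentation of $\Gamma$. Let $A \subset \Gamma$ be a ball about the identity, of positive radius at least the length of every relator. We regard $A$ as an alphabet, and write $e$ for the letter given by the identity. Let $A^*$ be the free monoid on $A$, and set
$$R := \{(x,y,x',y') \in A^4 \mid xy = x'y' \text{ in } \Gamma\}.$$
A \emph{move} on a word of $A^*$ replaces a subword $xy$ by $x'y'$, where $(x,y,x',y') \in R$.

\begin{lemma}
\label{lem:monoid}
As a monoid, $\Gamma$ is presented by the generators $A$, the relations $xy = x'y'$ for $(x,y,x',y') \in R$, and $e = 1$. If $w, w' \in A^*$ have the same value in $\Gamma$, then for all large $n$ the words $we^{n-|w|}$ and $w'e^{n-|w'|}$ are connected by moves.
\end{lemma}

\begin{proof}
The monoid with this presentation is a group, since it has the relations $x x^{-1} = ee$. Consider a word in the original generators and their inverses, of length at most the radius of $A$. By induction on its length, using relations of the form $xy = x'e$, it equals in this monoid the letter of $A$ that it represents. So the original generators generate the monoid and satisfy the original relators. This proves the first statement.

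Hence $w$ and $w'$ are connected by moves and by insertions and deletions of $e$. Since $xe \leftrightarrow ex$ is a move, we can take letters $e$ from the end of the word instead of inserting them, and send them there instead of deleting them.
\end{proof}

\begin{definition}
\label{def:G}
The group $G$ has \emph{horizontal} generators $x_a$, for $x \in A$ and $a \in \F_3$. It has \emph{vertical} generators $t_s$ for $s \in \F_3$, two generators $p_r, q_r$ for each $r \in R$, and $\theta$. Its relations are:
\begin{align}
t_s\, x_{s+s'} &= x_{s-s'}\, t_{s'} && \text{for } x \in A \text{ and } s, s' \in \F_3; \tag{R1}\\
p_r\, z_0 &= z_0\, p_r && \text{for } r \in R \text{ and } z \in A; \tag{R2}\\
p_r\, x_1 = x'_1\, q_r, \quad q_r\, y_1 &= y'_1\, p_r && \text{for } r = (x,y,x',y') \in R; \tag{R3}\\
\theta\, e_0 &= e_0^{-1}\, \theta. \tag{R4}
\end{align}
The epimorphism $\pi : G \to \Gamma$ is given by $x_a \mapsto x$, by $q_r \mapsto (x')^{-1}x$ for $r = (x,y,x',y')$, and by sending $t_s$, $p_r$ and $\theta$ to the identity.
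\end{definition}

The map $\pi$ respects the second relation in (R3) because $xy = x'y'$ in $\Gamma$, and it clearly respects the others.

For $w = x^{(1)} \cdots x^{(n)} \in A^*$ and $b \in \F_3^n$, we write $w_b := x^{(1)}_{b_1} \cdots x^{(n)}_{b_n}$. In particular, $w_0$ is the word with all marks equal to zero. We set $M := \{w_0 \mid w \in A^*\}$.

\begin{lemma}
\label{lem:npc}
The presentation in Definition \ref{def:G} defines a nonpositively curved square complex.
\end{lemma}

\begin{proof}
Every corner of a square joins a horizontal edge to a vertical one, so the link is bipartite. It remains to show that it has no multiple edges.

The generator $\theta$ occurs only in (R4), and that square has four distinct corners. Every other relation has the form $vh = h'v'$, with $v, v'$ vertical and $h, h'$ horizontal generators. Its four corners correspond to the pairs $(v,h')$, $(v,h)$, $(v',h)$ and $(v',h')$. These four types are distinguished by which ends of the two edges they join. So it suffices to check that a pair of a given type determines the relation.

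In (R1), such a pair determines $x$, one of $s, s'$, and one of $s+s', s-s'$. This determines $s$ and $s'$. The generator $q_r$ occurs once as $v$ and once as $v'$. The generator $p_r$ occurs as $v$ in the relations (R2), where $h = h' = z_0$ determines $z$, and in exactly one further relation, where the marks are $1$. The same holds for its occurrences as $v'$.
\end{proof}

\subsection{Conjugacy and quasimorphisms}

Let $n$ be a power of $3$, and let $S$ be the cyclic shift on $\F_3^n$, given by $(Ss)_i = s_{i+1}$. Then $(1-S)^n = 1 - S^n = 0$. So $1 + S = 2 - (1-S)$ is invertible, and
$$L := (1-S)(1+S)^{-1}$$
satisfies $L^n = 0$.

\begin{lemma}
\label{lem:conj}
Let $w \in A^*$ be a word whose length $n$ is a power of $3$.
\begin{enumerate}
\item For every $b \in \F_3^n$, the elements $w_b$ and $w_0$ are conjugate in $G$.
\item If $w'$ is obtained from $w$ by a move, then $w_0$ and $w'_0$ are conjugate in $G$.
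\end{enumerate}
\end{lemma}

\begin{proof}
Write $b = (1+S)s$, so that $Lb = (1-S)s$. Applying (R1) to each letter in turn, and using $s_{n+1} = s_1$, we get
\begin{equation}
\label{eq:row}
t_{s_1} w_b = w_{Lb}\, t_{s_1}.
\end{equation}
Since $L^n = 0$, this proves (1).

For (2), let $r \in R$ describe the move. Let $b$ equal $1$ at the two positions where the move takes place, and $0$ elsewhere. Then (R2) and (R3) give $p_r w_b = w'_b p_r$, and we conclude by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(1)]
Let $\phi$ be a homogeneous quasimorphism on $G$. By (R4) we have $\phi(e_0) = 0$. Suppose that $w, w' \in A^*$ have the same value in $\Gamma$. By Lemmas \ref{lem:monoid} and \ref{lem:conj}, there are $i, j \geq 0$ such that $w_0 e_0^i$ is conjugate to $w'_0 e_0^j$. Hence
$$|\phi(w_0) - \phi(w'_0)| \leq 2D(\phi).$$
The same bound holds for $w^m$ and $(w')^m$, for every $m \geq 1$. Therefore $\phi(w_0) = \phi(w'_0)$.

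So there is a function $\psi : \Gamma \to \R$ with $\psi \circ \pi = \phi$ on $M$. Since $M$ is a monoid mapping onto $\Gamma$, we have $D(\psi) \leq D(\phi)$, and $\psi(\gamma^m) = m\psi(\gamma)$ for $m \geq 0$. The bound $|\psi(\gamma^m) + \psi(\gamma^{-m})| \leq D(\psi)$ then shows that $\psi$ is homogeneous.

By Theorem \ref{thm:bavard}, it follows that $\scl_G(g) \leq \scl_\Gamma(\pi(g))$ for $g \in M$. The reverse inequality holds for any homomorphism.
\end{proof}

\subsection{Second homology}

For the second part of Theorem \ref{thm:transfer}, we repeat the argument in the central extensions $\widehat{G}$ and $\widehat{\Gamma}$. These are formed from the presentations in Definition \ref{def:G} and Lemma \ref{lem:monoid}. This subsection is not needed for Theorem \ref{thm:main}.

The group $\widehat{\Gamma}$ is generated by $A$, subject to the relations saying that $e$ and the elements
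$$\rho_r := (x'y')^{-1}xy, \qquad r = (x,y,x',y') \in R,$$
are central. These elements generate the kernel of $\widehat{\Gamma} \to \Gamma$. The formulas for $\pi$ define a homomorphism $\widehat{\pi} : \widehat{G} \to \widehat{\Gamma}$, which restricts to $\pi_*$ on $H_2(G)$.

In $\widehat{G}$ the relations of $G$ hold up to central errors, which we now name. Each $(a,b) \in \F_3^2$ can be written uniquely as $(s+s', s-s')$. We define $c_x(a,b)$, $c_r$ and $\kappa$ by
$$t_s x_a = x_b t_{s'}\, c_x(a,b), \qquad p_r x_1 y_1 = x'_1 y'_1 p_r\, c_r, \qquad \theta e_0 \theta^{-1} = e_0^{-1}\kappa.$$
We also set
$$d_x(a,b) := c_x(a,b)\,c_e(a,b)^{-1}, \qquad d_x := d_x(1,0), \qquad \sigma_r := c_r\, d_{x'} d_{y'} d_x^{-1} d_y^{-1}.$$
Then $\widehat{\pi}(c_x(a,b)) = 1$, $\widehat{\pi}(\sigma_r) = \rho_r$ and $\widehat{\pi}(\kappa) = e^2$.

\begin{lemma}
\label{lem:central}
Let $\phi \in Q(\widehat{G})$. If $w' \in A^*$ is obtained from $w$ by the move $r$, then
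$$\phi(w_0) = \phi(w'_0) + \phi(\sigma_r).$$
If $w'$ is obtained from $w$ by deleting a letter $e$, then $\phi(w_0) = \phi(w'_0) + \frac12\phi(\kappa)$.
\end{lemma}

\begin{proof}
We will use that if $c$ is central and $g$ is conjugate to $gc$, then $\phi(c) = 0$. For instance, $\phi$ vanishes on the errors in (R2).

Let $a_0, a_1, \ldots, a_m = a_0$ be elements of $\F_3$. Stacking the relations for the pairs $(a_{i-1},a_i)$ gives $Tx_{a_0} = x_{a_0}T'C_x$. Here $C_x = \prod_i c_x(a_{i-1},a_i)$, and $T, T'$ are words in the $t_s$ that do not depend on $x$. Thus $T$ is conjugate to both $T'C_x$ and $T'C_e$, and so
$$\sum_i \phi(d_x(a_{i-1},a_i)) = 0.$$
Applying this to the sequences $(0,0)$, $(a,0,a)$ and $(a,b,0,a)$, we obtain
\begin{equation}
\label{eq:cob}
\phi(d_x(0,0)) = 0, \qquad \phi(d_x(a,b)) = \phi(d_x(a,0)) - \phi(d_x(b,0)).
\end{equation}

Suppose first that $w = x^{(1)} \cdots x^{(n)}$, where $n$ is a power of $3$. In $\widehat{G}$, equation \eqref{eq:row} yields
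$$\phi(w_b) - \phi(w_{Lb}) = \sum_i \phi\big(c_e(b_i,(Lb)_i)\big) + \sum_i \phi\big(d_{x^{(i)}}(b_i,(Lb)_i)\big).$$
Sum this over $b, Lb, \ldots, L^{n-1}b$. By \eqref{eq:cob} the last terms telescope, and
$$\phi(w_b) - \phi(w_0) = \Theta(b) + \sum_i \phi\big(d_{x^{(i)}}(b_i,0)\big),$$
where $\Theta(b)$ does not depend on $w$. Take $b$ as in the proof of Lemma \ref{lem:conj}(2). Then
$$\phi(w_b) = \phi(w_0) + \Theta(b) + \phi(d_xd_y), \qquad \phi(w'_b) = \phi(w'_0) + \Theta(b) + \phi(d_{x'}d_{y'}).$$
Conjugation by $p_r$ gives $\phi(w_b) = \phi(w'_b) + \phi(c_r)$. Together these prove the first formula for words of length $n$.

For a general $w$, pad $w^m$ with letters $e$ until its length is a power of $3$, and apply the move $m$ times. This gives $m\,|\phi(w_0) - \phi(w'_0) - \phi(\sigma_r)| \leq 2$ for all $m$, so the first formula always holds.

Since $x_0e_0$ and $e_0x_0$ are conjugate, the first formula shows that $\phi(\sigma_r) = 0$ for $r = (x,e,e,x)$. So moving a letter $e$ within a word does not change $\phi$. If $w'$ is obtained from $w$ by deleting an $e$, it follows that $\phi(w_0^m) = \phi((w'_0)^m e_0^m)$ for all $m$. Hence $\phi(w_0) = \phi(w'_0) + \phi(e_0)$. Finally, $\phi(\kappa) = 2\phi(e_0)$ by the definition of $\kappa$.
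\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(2)]
Let $P$ be the free abelian group on $R \sqcup \{e\}$. Define $\zeta : P \to \widehat{\Gamma}$ by $r \mapsto \rho_r$ and $e \mapsto e$. Define $\xi : P \to \widehat{G}$ by $r \mapsto \sigma_r^2$ and $e \mapsto \kappa$. Then $\widehat{\pi}(\xi(u)) = \zeta(u)^2$ for all $u \in P$.

Consider the quotient of the monoid $A^* \times P$ by the relations $(xy,0) = (x'y',r)$, for $r = (x,y,x',y') \in R$, and $(e,0) = (1,e)$. As in Lemma \ref{lem:monoid}, it is a group. Eliminating the generators of $P$ leaves the presentation of $\widehat{\Gamma}$ given above. So $(w,u) \mapsto w\zeta(u)$ identifies this quotient with $\widehat{\Gamma}$.

Let $\phi \in Q(\widehat{G})$. By Lemma \ref{lem:central}, the formula
$$\psi(w\zeta(u)) := \phi(w_0) + \tfrac12\phi(\xi(u))$$
defines a function on $\widehat{\Gamma}$. As in the proof of part (1), we have $\psi \in Q(\widehat{\Gamma})$. Theorem \ref{thm:bavard} gives one inequality in
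$$\scl_{\widehat{G}}(\xi(u)) = 2\scl_{\widehat{\Gamma}}(\zeta(u)),$$
and the homomorphism $\widehat{\pi}$ gives the other.

If $\zeta(u) \in H_2(\Gamma)$, then both sides are finite. The abelianization of $\widehat{G}$ is torsion-free, so $\xi(u) \in \widehat{G}'$, and thus $\xi(u) \in H_2(G)$. By \eqref{eq:hopf} we get $\|\xi(u)\| = 2\|\zeta(u)\|$. It remains to lift $\alpha$ through $\zeta$ to a homomorphism $\Z^k \to P$, and to compose this lift with $\xi$.
\end{proof}

\section{Realizing right-computable values}

We now construct the groups to which Theorem \ref{thm:transfer} will be applied.

\subsection{A subshift}

For a subshift $Y$ with shift map $T$, let $C(Y,\Z)$ be the group of locally constant functions $Y \to \Z$. For $f \in C(Y,\Z)$ we write
$$f^{(n)} := \sum_{i=0}^{n-1} f \circ T^i, \qquad |f| := \lim_{n \to \infty} \frac1n \max_{y \in Y} |f^{(n)}(y)|.$$
The limit exists by subadditivity. Taking a limit of averages along extremal orbit segments, we find a $T$-invariant probability measure $\mu$ with $|\int f \, d\mu| = |f|$. A subshift is \emph{effective} if it is defined by a recursively enumerable set of forbidden words.

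\begin{proposition}
\label{prop:subshift}
There is an effective subshift $Y$ with the following property. For every $k$ and every right-computable seminorm $\nu$ on $\Z^k$, there is an injective homomorphism $v \mapsto f_v$ from $\Z^k$ to $C(Y,\Z)$ such that $|f_v| = \nu(v)$ for all $v$.
\end{proposition}

\begin{proof}
Consider triples $(k,m,W)$, where $k$ and $m$ are positive integers and $W \subset \Z^k \times \Q$ is a recursively enumerable set, given by a program. Fix an effective list $(k_\ell, m_\ell, W_\ell)_{\ell \geq 2}$ in which every such triple appears, and in which $k_\ell < \ell$.

We use the alphabet $\{-1,0,1,*\}$. An \emph{$\ell$-block} is a word $u$ of length $\ell - 1$ without stars. Its first $k_\ell$ letters form a vector $b(u) \in \Z^{k_\ell}$. Let $Y$ consist of the bi-infinite sequences $y$ that satisfy the following for all $\ell \geq 2$:
\begin{enumerate}
\item[(a)] If $y$ contains ${*}u{*}$ for an $\ell$-block $u$, then the positions of the stars in $y$ form a residue class modulo $\ell$.
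\item[(b)] If $y$ contains ${*}u_1{*}\cdots{*}u_n{*}$ for $\ell$-blocks $u_i$, then for all $(v,q) \in W_\ell$,
$$m_\ell\, |\langle v, b(u_1) + \cdots + b(u_n)\rangle| \leq qn + m_\ell \|v\|_1.$$
\end{enumerate}
Any violation is witnessed by a finite subword, and these subwords can be enumerated. So $Y$ is effective.

Given $\nu$, let $W = \{(v,q) \mid \nu(v) < q\}$, and let $m$ be a positive integer that bounds $\nu$ on the standard basis. Choose $\ell$ corresponding to $(k,m,W)$. Set $f_v(y) := \ell m \langle v, b(u)\rangle$ if $y_0 \cdots y_\ell = {*}u{*}$ for an $\ell$-block $u$, and $f_v(y) := 0$ otherwise.

A sequence of $\ell$-blocks, of which one has a standard basis vector and all others have vector zero, satisfies (b). Hence $v \mapsto f_v$ is injective. For each rational $q > \nu(v)$, conditions (a) and (b) give $|f_v^{(n)}(y)| \leq qn + O(1)$ uniformly in $y$. So $|f_v| \leq \nu(v)$.

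For the converse, fix $v$. By the Hahn--Banach theorem, there is $\eta \in \R^k$ with $\langle v, \eta\rangle = \nu(v)$ and $|\langle v', \eta\rangle| \leq \nu(v')$ for all $v' \in \Z^k$. The coordinates of $\eta/m$ lie in $[-1,1]$. So we can form a sequence $y$ out of $\ell$-blocks $u_i$, for $i \in \Z$, with
$$b(u_i) = \lfloor (i+1)\eta/m \rfloor - \lfloor i\eta/m \rfloor,$$
where integer parts are taken coordinatewise. The sum of $n$ consecutive vectors $b(u_i)$ differs from $n\eta/m$ by less than $1$ in each coordinate. Thus $y \in Y$, and $f_v^{(n\ell)}(y) = n\ell\,\nu(v) + O(1)$. So $|f_v| \geq \nu(v)$.
\end{proof}

\subsection{From frequencies to stable commutator length}

Let $K$ be the preimage of the $(2,3,7)$ triangle group in the universal cover of $\mathrm{PSL}_2(\R)$. It is the fundamental group of the Brieskorn manifold $\Sigma(2,3,7)$, which is an aspherical homology sphere \cite{milnor}. So $K$ is finitely presented, and $H_1(K) = H_2(K) = 0$.

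The group $K$ acts on $\R$ by increasing homeomorphisms, with a central element $z$ acting as the unit translation. The triangle group contains surface groups of arbitrarily large genus $g$, with Euler number $\pm(2g-2)$. For each of them, $z^{2g-2}$ is a product of $g$ commutators. Hence $\scl_K(z) \leq \frac12$.

Let $C(Y,K)$ be the group of locally constant functions from the subshift of Proposition \ref{prop:subshift} to $K$. We define
$$\Lambda := C(Y,K) \rtimes \langle t \rangle,$$
where $t$ has infinite order and acts by the shift. For $f \in C(Y,\Z)$, let $z^f \in C(Y,K)$ be the function $y \mapsto z^{f(y)}$.

\begin{lemma}
\label{lem:Lambda}
The group $\Lambda$ is finitely generated and recursively presented. Moreover $\Lambda' = C(Y,K)$ and $H_2(\Lambda) = 0$.
\end{lemma}

\begin{proof}
For a clopen set $U \subset Y$, let $K_U$ be the group of functions that are constant on $U$ and trivial elsewhere. Since $K$ is perfect, $[K_U,K_V] = K_{U \cap V}$. So $\Lambda$ is generated by $t$ and the groups $K_U$, where $U$ ranges over the four sets determined by the value of $y_0$.

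A word in these generators represents an element $ht^i$ with $h \in C(Y,K)$. From the word we can compute $i$, an integer $n$, and an expression for $h(y)$ in the generators of $K$ for each possible pattern $y_{-n} \cdots y_n$. The word is trivial if and only if $i = 0$ and each pattern either gives the identity of $K$ or does not occur in $Y$. The first condition is recursively enumerable because $K$ is finitely presented. The second is so by compactness, because $Y$ is effective. Thus $\Lambda$ is recursively presented.

Finally, $C(Y,K)$ is a directed union of finite direct powers of $K$. Its first and second homology therefore vanish, and the Wang sequence gives the last statement.
\end{proof}

\begin{proposition}
\label{prop:freq}
For every $f \in C(Y,\Z)$ we have $\scl_\Lambda(z^f) = \frac12 |f|$.
\end{proposition}

\begin{proof}
The function $nf - f^{(n)}$ has the form $g - g \circ T$ with $g \in C(Y,\Z)$. So $z^{nf}$ is the product of $z^{f^{(n)}}$ and one commutator. Commutators in $C(Y,K)$ are computed pointwise, and so
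$$\cl_\Lambda(z^{nf}) \leq 1 + \max\big\{\cl_K(z^j) \;\big|\; |j| \leq \max_y |f^{(n)}(y)|\big\} \leq \tfrac12 n|f| + o(n).$$

For the lower bound, after replacing $f$ by $-f$ if necessary, choose an invariant probability measure $\mu$ with $\int f\,d\mu = |f|$. For $g \in K$ let $\delta(g) := \max_{x \in \R}(g(x) - x)$. Then $\delta$ is subadditive and $\delta(z^j) = j$. Since $g$ is increasing and commutes with the unit translation, we also have $\delta(g) + \delta(g^{-1}) \leq 1$. Define
$$\bar\delta(ht^i) := \int \delta(h(y))\,d\mu(y).$$
By invariance of $\mu$, the function $\bar\delta$ is subadditive on $\Lambda$ and satisfies $\bar\delta(\lambda) + \bar\delta(\lambda^{-1}) \leq 1$. So it is at most $2$ on commutators, and
$$n|f| = \bar\delta(z^{nf}) \leq 2\cl_\Lambda(z^{nf}). \qedhere$$
\end{proof}

\subsection{Finite presentation}

By Higman's theorem \cite{higman}, $\Lambda$ embeds in a finitely presented group $H$. Such an embedding may well decrease $\scl$. We therefore attach $H$ only along a subgroup on which the relevant quasimorphisms vanish. Let $\Delta \cong \Lambda$ be the diagonal of $\Lambda \times \Lambda$, and set
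$$E := (\Lambda \times \Lambda) *_\Delta H.$$

\begin{proposition}
\label{prop:E}
The group $E$ is finitely presented. For all $\lambda \in \Lambda'$ we have
$$\scl_E(\lambda,\lambda^{-1}) = \scl_{\Lambda \times \Lambda}(\lambda,\lambda^{-1}) = \scl_\Lambda(\lambda).$$
\end{proposition}

\begin{proof}
Write $\Lambda = F/N$ with $F$ free of finite rank, and let $j : F \to H$ be the induced map. Since $H_2(\Lambda) = 0$, the group $N/[F,N]$ embeds in the abelianization of $F$. So it is generated by the image of a finite set $N_0 \subset N$.

Let $E_0$ be the quotient of $(F \times F) * H$ by the relations $(x,x) = j(x)$, for $x$ in a basis of $F$, and $(n,1) = 1$, for $n \in N_0$. This group is finitely presented. For every $n \in N$ we have $(n,n) = 1$ in $E_0$. Thus $(n,1) = (1,n^{-1})$ commutes with $F \times 1$, and so $[F,N] \times 1$ has trivial image in $E_0$. By the choice of $N_0$ the same holds for $N \times 1$, and hence also for $1 \times N$. Therefore $E_0 \cong E$.

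If $\lambda^m$ is a product of $n$ commutators, then so is $\lambda^{-m}$, and so is $(\lambda,\lambda^{-1})^m$. Hence
$$\scl_E(\lambda,\lambda^{-1}) \leq \scl_{\Lambda \times \Lambda}(\lambda,\lambda^{-1}) \leq \scl_\Lambda(\lambda).$$
Conversely, let $\psi \in Q(\Lambda)$, and set $\phi(g,h) := \frac12(\psi(g) - \psi(h))$. Then $\phi \in Q(\Lambda \times \Lambda)$ vanishes on $\Delta$. Lemma \ref{lem:amalgam}(1) gives
$$\psi(\lambda) = \phi(\lambda,\lambda^{-1}) \leq 2\scl_E(\lambda,\lambda^{-1}),$$
and we conclude by Theorem \ref{thm:bavard}.
\end{proof}

\begin{corollary}
\label{cor:beta}
For every right-computable seminorm $\nu$ on $\Z^k$, there is an injective homomorphism $\beta : \Z^k \to (\Lambda \times \Lambda)'$ such that $\scl_E(\beta(v)) = \scl_{\Lambda \times \Lambda}(\beta(v)) = \nu(v)$ for all $v$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:subshift} to $2\nu$, and set $\beta(v) := (z^{f_v}, z^{-f_v})$. The values are given by Propositions \ref{prop:freq} and \ref{prop:E}.
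\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be the group obtained by applying Theorem \ref{thm:transfer} to $\Gamma = E$. If $\alpha \geq 0$ is right-computable, then $v \mapsto \alpha|v|$ is a right-computable seminorm on $\Z$. So $\alpha \in \scl(E)$ by Corollary \ref{cor:beta}, and $\alpha \in \scl(G)$ by Theorem \ref{thm:transfer}(1).

Conversely, $G$ is finitely presented, so we can enumerate all the ways of writing a power of a given element as a product of commutators. Hence every number in $\scl(G)$ is right-computable, as observed in \cite{heuer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
For a finite complex, we can enumerate the simplicial maps from triangulated closed oriented surfaces, together with their homology classes. By \eqref{eq:norm}, the Gromov norm is then right-computable on any subgroup $\Z^k$.

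Conversely, let $\nu$ be right-computable. Apply Corollary \ref{cor:beta} to $\nu/16$, and let $B$ be the image of $\beta$. Form the doubles
$$\Gamma_0 := (\Lambda \times \Lambda) *_B (\Lambda \times \Lambda), \qquad \Gamma := E *_B E.$$
The group $\Gamma$ is finitely presented, and there is a natural map $\Gamma_0 \to \Gamma$.

The Mayer--Vietoris map $\partial : H_2(\Gamma_0) \to B$ is onto, because $B \leq (\Lambda \times \Lambda)'$. Its kernel is generated by two copies of $H_2(\Lambda \times \Lambda)$. By Lemma \ref{lem:Lambda} and the K\"unneth formula, each copy is generated by the class of a torus. So the Gromov norm vanishes on $\ker \partial$. Choose a homomorphism $\alpha_0 : \Z^k \to H_2(\Gamma_0)$ with $\partial\alpha_0 = \beta$, and let $\alpha$ be its composition with $H_2(\Gamma_0) \to H_2(\Gamma)$.

Suppose that $\beta(v)^m$ is a product of $n$ commutators in $\Lambda \times \Lambda$. Doubling the corresponding surface gives a closed surface of genus $2n$, whose class is $m\alpha_0(v)$ modulo $\ker\partial$. Therefore
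$$\|\alpha(v)\| \leq \|\alpha_0(v)\| \leq 8\scl_{\Lambda \times \Lambda}(\beta(v)) = \tfrac12\nu(v).$$
On the other hand, Lemma \ref{lem:amalgam}(2) gives $\|\alpha(v)\| \geq 8\scl_E(\beta(v)) = \frac12\nu(v)$.

Theorem \ref{thm:transfer}(2) now provides $\tilde\alpha : \Z^k \to H_2(G)$ with $\|\tilde\alpha(v)\| = \nu(v)$. It is injective, since $\partial\pi_*\tilde\alpha(v) = \beta(2v)$. Finally, the square complex is aspherical, so its second homology is $H_2(G)$, with the same Gromov norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sv}]
Simplicial volumes of closed manifolds are right-computable \cite[Theorem E]{hl2}. Conversely, let $\alpha \geq 0$ be right-computable. By Theorem \ref{thm:norm}, there are a compact nonpositively curved square complex $X$ and a class $a \in H_2(X)$ with $\|a\| = \alpha/6$.

Let $\Sigma$ be a closed oriented surface of genus two. For any class $a$ of degree two, $\|a \times [\Sigma]\| = 6\|a\|$ \cite[Theorem E]{hl1}. By Thom's theorem, the integral class $a \times [\Sigma] \in H_4(X \times \Sigma)$ is represented by a map from a closed connected oriented smooth $4$-manifold. After surgery, we may assume that this map is an isomorphism on fundamental groups \cite[Section 8]{hl1}. Such a map preserves the $\ell^1$-seminorm, by Gromov's mapping theorem \cite{vbc}. So the manifold has simplicial volume $\alpha$, and its fundamental group $\pi_1(X) \times \pi_1(\Sigma)$ is CAT(0).
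\end{proof}

\section{Further examples}

Hu proved that every compact nonpositively curved piecewise Euclidean polyhedron is a retract of a closed nonpositively curved PL manifold \cite{hu}. The inclusion of a retract preserves $\scl$ and the Gromov norm. So Theorems \ref{thm:main} and \ref{thm:norm} remain true with closed locally CAT(0) manifolds in place of square complexes.

If we give up nonpositive curvature, a simpler transfer produces residually finite examples. It is based on the constructions of Mihailova \cite{mihailova} and Miller \cite{miller}.

\begin{proposition}
There is a semidirect product of two finitely generated free groups in which the finite values of $\scl$ are exactly the non-negative right-computable numbers.
\end{proposition}

\begin{proof}
Write $E = F/N$, where $F$ has a finite basis $\mathcal{X}$ and $N$ is normally generated by a finite set $\mathcal{R}$. Consider the automorphisms of $F * \langle y \rangle$ that fix $F$ and send $y$ to $yr$, for $r \in \mathcal{R}$, or to $x^{-1}yx$, for $x \in \mathcal{X}$. Let $V$ be the semidirect product of $F * \langle y \rangle$ with the free group on these automorphisms. The map $F \to E$ extends to $V$, by sending all other generators to the identity.

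For every $n \in N$, a product of these automorphisms and their inverses sends $y$ to $yn$. So $y$ and $yn$ are conjugate in $V$. Thus every $\phi \in Q(V)$ is bounded on $N$, and by homogeneity $\phi|_F$ descends to an element of $Q(E)$. By Theorem \ref{thm:bavard}, each element of $F$ has the same $\scl$ in $V$ as its image has in $E$. As $V$ is finitely presented, we conclude as in Theorem \ref{thm:main}.
\end{proof}

Such a semidirect product is residually finite, by a theorem of Mal'cev \cite{miller}. Our methods do not produce linear groups. Nor do they control the fundamental class of a nonpositively curved manifold: the manifolds of Corollary \ref{cor:sv} have CAT(0) fundamental group, but are not aspherical. This leaves the following open.

\begin{question}
Is every non-negative right-computable number the $\scl$ of an element of a finitely presented linear group? Is it the simplicial volume of a closed locally CAT(0) manifold?
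\end{question}

\end{document}
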